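\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\P{\mathbb P}
\def\D{\mathbb D}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\fa{\mathfrak a}
\def\eps{\varepsilon}
\def\bif{\mathrm{bif}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\supp}{supp}

\title{Sharp entropy estimates for the bifurcation measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De Th\'elin, Gauthier and Vigny proved that the bifurcation measure of an $m$-dimensional holomorphic family of rational maps of degree $d$ has entropy $m\log d$. We show that, at almost every parameter, the entropy seen at scale $\eps$ differs from $m\log d$ by at most a power of $\eps$. In the moduli spaces of rational maps and of polynomials, the difference is exactly $\eps^{2\log d/L+o(1)}$, where $L$ is the Lyapunov function.

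We also answer two of their questions. Measures of maximal bifurcation entropy need not be equivalent, but they force the same statistics on critical orbits. The parametric Lyapunov exponents are equal to $L$ almost everywhere. As an application, the bifurcation measure has pointwise dimension $m\log d/L$.
\end{abstract}

\maketitle

\noindent\textbf{Keywords.} Bifurcation measure, bifurcation entropy, Brin--Katok formula, Lyapunov exponents, pointwise dimension.

\smallskip
\noindent\textbf{Mathematics Subject Classification (2020):} 37F46, 37F10, 37B40, 32U40.

\tableofcontents

\section{Introduction}

Three classical facts describe the equilibrium measure $\mu_f$ of a rational map $f$ of degree $d\geq2$.
\begin{itemize}
\item It is the only invariant probability measure of maximal entropy $\log d$ \cite{Ly}.
\item Its Lyapunov exponent $L(f)$ is at least $\frac12\log d$, with equality only for Latt\`es maps \cite{Zd}.
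\item Its pointwise dimension is $\log d/L(f)$ almost everywhere \cite{Ma}.
\end{itemize}
This article is concerned with their counterparts in parameter space.

Let $\hat f(\lambda,z)=(\lambda,f_\lambda(z))$ be a holomorphic family of rational maps of degree $d$, parametrized by a connected Hermitian manifold $\Lambda$ of dimension $m$, with marked critical points $c_1,\dots,c_{2d-2}$. We write $\mu_\lambda=\mu_{f_\lambda}$ and $L(\lambda)=L(f_\lambda)$, and we measure derivatives in the spherical metric. A \emph{marked point} is a holomorphic map $a:\Lambda\to\P^1$. We set $a_n(\lambda)=f_\lambda^n(a(\lambda))$ and denote by $T_a$ its bifurcation current. The bifurcation measure \cite{DeM,BB} is $\mu_\bif=(\sum_iT_{c_i})^m$. We always assume that $\mu_\bif\neq0$.

De Th\'elin, Gauthier and Vigny \cite{DGV1} attached an entropy to this situation, by means of the distances
\[d_n(\lambda,\lambda')=\max\Big(\dist(\lambda,\lambda'),\ \max_{i}\max_{0\leq j\leq n}\dist\big(c_{i,j}(\lambda),c_{i,j}(\lambda')\big)\Big).\]
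Let $B_n(\lambda,\eps)$ be the open balls of $d_n$, and let $\cN_n(X,\eps)$ be the largest cardinality of a $(d_n,\eps)$-separated subset of $X$.

\begin{definition}
The \emph{bifurcation entropy} of $X\Subset\Lambda$ is
\[h(X)=\lim_{\eps\to0}\limsup_{n}\tfrac1n\log\cN_n(X,\eps).\]
For a Radon measure $\nu$, we denote by $\underline h_\nu(\lambda,\eps)$ and $\overline h_\nu(\lambda,\eps)$ the lower and upper limits of $-\frac1n\log\nu(B_n(\lambda,\eps))$. We say that $\nu$ has \emph{maximal local entropy} if $\lim_{\eps\to0}\underline h_\nu(\lambda,\eps)=m\log d$ for $\nu$-almost every $\lambda$.
\end{definition}

The main theorem of \cite{DGV1} says that sets of positive $\mu_\bif$-measure have entropy $m\log d$, the largest possible value. It comes from a locally uniform bound $\mu_\bif(B_n(\lambda,\eps))\leq e^{\gamma n}d^{-mn}$, where $\gamma\to0$ as $\eps\to0$. That bound is obtained from Yomdin's theory, and no rate is given for $\gamma$. We prove the following.

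\begin{Theorem}\label{A}
For $\mu_\bif$-almost every $\lambda$, there are $C,\alpha,\eps_0>0$ such that, for all $n\geq2$ and $0<\eps\leq\eps_0$,
\[C^{-1}n^{-2}\eps^{2m+1}\ \leq\ d^{mn}\,\mu_\bif\big(B_n(\lambda,\eps)\big)\ \leq\ n^C\exp(Cn\eps^\alpha).\]
\end{Theorem}

Thus $\mu_\bif(B_n(\lambda,n^{-1/\alpha}))=d^{-mn}n^{O(1)}$. By Lemmas~\ref{volume} and~\ref{cover} below, every Borel set $X\Subset\Lambda$ of positive measure satisfies, for suitable constants and small $\eps$,
\[n^{-C}e^{-Cn\eps^\alpha}d^{mn}\leq\cN_n(X,\eps)\leq C\eps^{-2m}d^{mn}.\]
This contains the main theorem of \cite{DGV1}.

The exponential factor cannot be removed, and in the principal examples we find its exact size. Call the family \emph{maximal} if the critical points $c_i$ with $i>m$ are fixed by $f_\lambda$ for all $\lambda$. This covers the smooth local parametrizations of the critically marked moduli spaces of rational maps ($m=2d-2$) and of polynomials ($m=d-1$).

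\begin{Theorem}\label{B}
In a maximal family, for $\mu_\bif$-almost every $\lambda$, both $m\log d-\underline h_{\mu_\bif}(\lambda,\eps)$ and $m\log d-\overline h_{\mu_\bif}(\lambda,\eps)$ are equal to
\[\eps^{\frac{2\log d}{L(\lambda)}+o(1)}\qquad\text{as }\eps\to0.\]
\end{Theorem}

In particular, no fixed scale sees the whole entropy. For polynomials the defect is $\eps^{2+o(1)}$.

It is asked in \cite{DGV1} whether a measure that shares the entropy properties of $\mu_\bif$ must be equivalent to it. The answer is negative, and uniqueness holds instead for the statistics of the critical orbits. For $I\subset\{1,\dots,2d-2\}$ with $m$ elements, let $e_n^I(\lambda)$ be the uniform probability measure on the first $n$ points of the orbit $(c_{i,j}(\lambda))_{i\in I}$, $j\geq0$, in $(\P^1)^m$. With $W$ the Kantorovich distance, put
\[\Delta_n(\lambda)=\min_IW\big(e_n^I(\lambda),\mu_\lambda^{\otimes m}\big).\]

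\begin{Theorem}\label{U}
\begin{enumerate}
\item For every compact set $K$ and every $\delta>0$ there is $\vartheta>0$ such that, for every $\eps>0$ and all large $n$,
\[\cN_n\big(K\cap\{\Delta_n\geq\delta\},\eps\big)\leq e^{-\vartheta n}d^{mn}.\]
\item Let $\nu$ be a Radon measure. If all compact sets of positive $\nu$-measure have entropy $m\log d$, then $\liminf\Delta_n=0$ $\nu$-almost everywhere. If $\nu$ has maximal local entropy, then $\Delta_n\to0$ $\nu$-almost everywhere.
\item There is a measure of maximal local entropy which has the same support as $\mu_\bif$ and is singular with respect to it.
\end{enumerate}
\end{Theorem}

The second question of \cite{DGV1} is whether the critical values have Lyapunov exponent $L(\lambda)$ for $\mu_\bif$-almost every $\lambda$, at least in the moduli space. The proof of Theorem~\ref{A} goes through a positive answer.

\begin{Theorem}\label{E}
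Let $\kappa>0$.
\begin{enumerate}
\item Let $a$ be a marked point and $S$ a positive closed current of bidimension $(1,1)$ on $\Lambda$. For $T_a\wedge S$-almost every $\lambda$, the orbit of $a(\lambda)$ equidistributes towards $\mu_\lambda$ and, for every large enough $N$,
\[\log|(f_\lambda^n)'(a_N(\lambda))|=nL(\lambda)+O(n^{1/2+\kappa}).\]
In a maximal family, this holds $\mu_\bif$-almost everywhere for $a=c_1,\dots,c_m$, with $N=1$.
\item For $\mu_\bif$-almost every $\lambda$, as $r\to0$,
\[\log\mu_\bif(B(\lambda,r))=\frac{m\log d}{L(\lambda)}\log r+O\big(|\log r|^{1/2+\kappa}\big).\]
\end{enumerate}
\end{Theorem}

So almost every map in the moduli space is Collet--Eckmann. We also deduce that $\mu_\bif$ is singular with respect to Lebesgue measure in every family, and that it has dimension exactly $d-1$ in the space of degree $d$ polynomials.

For $z^d+\lambda$, the value of the exponent is due to Graczyk and \'Swi\k{a}tek \cite{GS}; see also Smirnov \cite{Sm} for the Collet--Eckmann property and Makarov \cite{Mak} for the dimension. Dujardin and Favre \cite{DF} proved that almost every polynomial is topologically Collet--Eckmann. For general algebraic families, the best estimate we know of is the lower bound $\frac12\log d$ of \cite{DGV2}, valid for the trace measure of $T_a$; on curves it is refined there in terms of the packing dimension. Ji and Xie \cite{JX} proved polynomial recurrence and a similarity between phase and parameter spaces for almost every parameter on an algebraic curve. De Th\'elin \cite{dT} proved an exponential mixing theorem for algebraic families, concerning the pull-backs of a fixed measure under $\lambda\mapsto(a_{i,n}(\lambda))_i$. Lower bounds for the upper pointwise dimension at special parameters appear in \cite{Ga1,DGV1}, and absolutely continuous bifurcation measures are studied in \cite{Ga2}.

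Our starting point is a decay of correlations between two times of the orbit of a marked point. It is obtained by the $dd^c$ method, in the spirit of \cite{DNS,dT}, and it shows that typical orbits expand with only polynomial losses. A second integration by parts gives transversality almost everywhere. As in \cite{AGMV,JX}, we then transfer information from phase space to parameter space: small Bowen balls become polydiscs. At a fixed scale $\eps$, entropy is lost when an orbit passes within about $\eps$ of a critical point, because two inverse branches can no longer be told apart. Counting these passages gives Theorems~\ref{A} and~\ref{B}. We do not determine the exact rate in non-maximal families, and we do not treat the endomorphisms of $\P^q$, $q\geq2$, which \cite{DGV1} also covers.

Section~\ref{prelim} contains the tools. Section~\ref{orbits} studies the orbits of marked points at typical parameters. The estimates on entropy and dimension are proved in Section~\ref{entropy}.

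\section{Preliminaries}\label{prelim}

\subsection{Background on bifurcation currents}
Our statements are local and do not depend on the Hermitian metric. So we take for $\Lambda$ a ball of $\C^m$, with its Euclidean distance and form $\omega_\Lambda$, and we assume that all data extend to a larger ball. Throughout, $K\subset\Lambda$ is compact and $\chi\geq0$ is a smooth function with compact support in $\Lambda$. The constants $C,A>1$ may change from line to line. We use $A$ in bounds of the form $A^l$, which come from the derivatives of $\hat f^l$ of order at most three.

Let $\omega=dd^c\frac12\log(1+|z|^2)$ be the Fubini--Study form of mass one, and let $\Omega=\omega+\omega_\Lambda$. A \emph{centered coordinate} at $z\in\P^1$ is a coordinate $x$ vanishing at $z$, obtained from the standard one by a rotation. The distance to $z$ is then $\arctan|x|$. Spherical discs are denoted by $\D(z,r)$.

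We recall some standard facts, see \cite{DF,DGV1}. The fibered Green current is $\widehat T=\omega+dd^cg$ with $g$ continuous. It satisfies $\hat f^*\widehat T=d\widehat T$, and its slice at $\lambda$ is $\mu_\lambda$. Hence
\begin{equation}\label{green}
\widehat T=\theta_l+d^{-l}dd^c(g\circ\hat f^l),\qquad\theta_l=d^{-l}(\hat f^l)^*\omega.
\end{equation}
For a marked point $a$, put $\hat a_n(\lambda)=(\lambda,a_n(\lambda))$. Then $T_a=\hat a_0^*\widehat T$, and
\begin{equation}\label{Ta}
d^nT_a=T_{a_n}=a_n^*\omega+dd^c(g\circ\hat a_n).
\end{equation}
In particular $a_n^*\omega$ has a potential bounded by $Cd^n$. The Chern--Levine--Nirenberg (CLN) inequality gives, for marked points $a_1,\dots,a_p$,
\begin{equation}\label{CLN}
\int_K\omega_\Lambda^{m-p}\wedge a_{1,n_1}^*\omega\wedge\dots\wedge a_{p,n_p}^*\omega\leq Cd^{n_1+\dots+n_p}.
\end{equation}
Since $T_a\wedge T_a=0$, we have $\mu_\bif=m!\sum_{\#I=m}\mu_I$, where $\mu_I=\bigwedge_{i\in I}T_{c_i}$. These measures give no mass to proper analytic sets.

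For a tuple $\fa=(a_i)$ of marked points, we define $d_{\fa,n}$, $B_{\fa,n}$ and $\cN_{\fa,n}$ as in the introduction, with the $a_i$ in place of the $c_i$.

\subsection{A volume lemma and a covering lemma}
The first lemma is Gromov's argument \cite{Gr}, which is also used in \cite{DGV1}. Put $\Theta_n=\omega_\Lambda+\sum_i\sum_{j\leq n}a_{i,j}^*\omega$.

\begin{lemma}\label{volume}
For $\lambda\in K$ and small $\eps$, we have $\int_{B_{\fa,n}(\lambda,\eps)}\Theta_n^m\geq C^{-1}\eps^{2m}$. Moreover, $\cN_{\fa,n}(K,\eps)\leq C\eps^{-2m}d^{mn}$ for all $\eps\leq1$.
\end{lemma}
\begin{proof}
Read the graph of $(a_{i,j})_{i,j\leq n}$ in coordinates centered at the points $a_{i,j}(\lambda)$. Its intersection with the Euclidean ball of radius $\eps$ lies above $B_{\fa,n}(\lambda,\eps)$. By Lelong's inequality, whose constant depends only on $m$, this intersection has volume at least $C^{-1}\eps^{2m}$. This gives the first claim. The balls of radius $\eps/2$ around the points of a separated set are disjoint, and $\Theta_n^m$ has mass $O(d^{mn})$ near $K$ by \eqref{CLN}. This gives the second claim.
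\end{proof}

\begin{lemma}\label{cover}
Let $\nu,\nu'$ be finite measures on $\Lambda$, let $X\Subset\Lambda$ and let $t>0$. Then
\begin{align*}
\nu\{\lambda\in X:\nu(B_{\fa,n}(\lambda,\eps))\leq t\}&\leq t\,\cN_{\fa,n}(X,\eps),\\
\nu\{\lambda\in X:\nu'(B_{\fa,n}(\lambda,\eps))>t\,\nu(B_{\fa,n}(\lambda,2\eps))\}&\leq\nu'(\Lambda)/t.
\end{align*}
\end{lemma}
\begin{proof}
Cover the first set by the $\eps$-balls around a maximal $\eps$-separated subset. Cover the second by the $2\eps$-balls around a maximal $2\eps$-separated subset, and note that the concentric $\eps$-balls are disjoint.
\end{proof}

We apply these lemmas to dyadic values of $\eps$ and use the Borel--Cantelli lemma. We find that for $\nu$-almost every $\lambda$ there is $C$ such that
\begin{equation}\label{lower}
\nu(B_{\fa,n}(\lambda,\eps))\geq C^{-1}n^{-2}\eps^{2m+1}d^{-mn}\qquad(n\geq1,\ \eps\leq1).
\end{equation}
The finitely many exceptional pairs $(n,\eps)$ are absorbed in $C$, as we may assume $\lambda\in\supp\nu$. Likewise, given $b>0$, for $\nu$-almost every $\lambda$ and all large $n$,
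\begin{equation}\label{compare}
\nu'(B_n(\lambda,\eps))\leq n^2\,\nu(B_n(\lambda,4\eps))\qquad(n^{-b}\leq\eps\leq1).
\end{equation}

\subsection{A lemma on small derivatives}
\begin{lemma}\label{small}
There are $C,\alpha_0>0$ such that, for all $\lambda\in\Lambda$, $j\geq1$ and $t>0$,
\[\mu_\lambda\{|(f_\lambda^j)'|\leq td^{j/2}\}\leq Ct^{\alpha_0}.\]
\end{lemma}
\begin{proof}
We may assume $t\leq1$. Let $f=f_\lambda$ and $u=d^{-j}|(f^j)'|^2$, so that $d^{-j}(f^j)^*\omega=u\,\omega$. Write $f^j=[P_0:P_1]$ and let $s>0$. The function $(u+s)(|P_0|^2+|P_1|^2)^2$ is a sum of squared moduli of holomorphic functions. So $dd^c\log(u+s)+4(f^j)^*\omega$ is a positive measure, of mass $4d^j$.

It follows that $\psi=\log\frac{u+2t^2}{u+t^2}$ has Laplacian of total mass at most $8d^j$. Moreover $0\leq u\psi\leq t^2$, and $\psi\geq\log\frac32$ where $u\leq t^2$. Formula \eqref{green} at time $j+l$ gives
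\[\int\psi\,d\mu_\lambda\leq A^l\int\psi u\,\omega+Cd^{-l}\leq A^lt^2+Cd^{-l}.\]
Take $l=\lfloor\log(1/t)/\log A\rfloor$.
\end{proof}

\subsection{A shadowing lemma}
Fix $\beta=3/\alpha_0$, and write $q=q_n=n^{\beta+1}$ from now on. Let $\lambda_0\in K$, and let $(z_k)_{k\geq0}$ be an orbit of $f_{\lambda_0}$ such that
\begin{equation}\label{exp}
|(f_{\lambda_0}^j)'(z_k)|\geq C^{-1}(k+1)^{-\beta}d^{j/4}\qquad(j,k\geq0).
\end{equation}
Choose centered coordinates at the points $z_j$. Let $F_j(t,x)$ be the map $f_{\lambda_0+t}$, read in the coordinates at $z_j$ and $z_{j+1}$. Put
\[M_{j,l}=\prod_{j\leq k<l}\partial_xF_k(0,0),\qquad M_n=M_{0,n}.\]
By \eqref{exp}, for large $n$,
\begin{equation}\label{sum}
\sum_{l\geq j}|M_{j,l}|^{-1}\leq q\qquad(0\leq j\leq n).
\end{equation}

\begin{lemma}\label{shadow}
Let $n$ be large, in terms of $K$ and the constant in \eqref{exp}. For $|t|,|w|\leq q^{-5}$, there is a unique sequence $x_0,\dots,x_n$ with $x_{j+1}=F_j(t,x_j)$, $x_n=w$ and $|x_j|\leq q^{-3}$. It satisfies $|x_j|\leq q^2\max(|t|,|w|)$. The function $x_0=\sigma(t,w)$ is holomorphic, and $|M_n\partial_w\sigma-1|\leq\frac12$.
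\end{lemma}
\begin{proof}
Write $F_j(t,x)=M_{j,j+1}x+R_j(t,x)$. Then $|R_j(t,0)|\leq C|t|$ and $|\partial_xR_j|\leq C(|t|+|x|)$. The sequences we look for are the fixed points of the map
\[(x_j)_{j<n}\longmapsto\Big(\frac w{M_{j,n}}-\sum_{l=j}^{n-1}\frac{R_l(t,x_l)}{M_{j,l+1}}\Big)_{j<n}.\]
By \eqref{sum}, this map is $Cq^{-2}$-Lipschitz for the sup norm on the polydisc of radius $q^{-3}$. It sends $0$ to a point of norm at most $\frac12q^2\max(|t|,|w|)$. The contraction principle gives all the claims but the last. Finally, $M_n\partial_w\sigma$ is the product of the $n\leq q$ numbers $M_{j,j+1}/\partial_xF_j(t,x_j)$, each of which is $1+O(q^{-2})$.
\end{proof}

\section{Orbits of marked points at typical parameters}\label{orbits}

In the first two subsections, $a$ is a marked point, $S$ is a positive closed current of bidimension $(1,1)$, and $\nu=T_a\wedge S$. For a function $\varphi$ on $\Lambda\times\P^1$, we set $\bar\varphi(\lambda)=\int\varphi(\lambda,\cdot)\,d\mu_\lambda$.

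\subsection{Decay of correlations}
\begin{proposition}\label{decay}
For $0<\gamma\leq1$, there are $C>0$ and $\rho<1$ such that, for all $\gamma$-H\"older functions $\varphi,\psi$ on $\Lambda\times\P^1$ and all $0\leq k\leq n$,
\[\Big|\int\chi\cdot(\psi\circ\hat a_k)\,(\varphi\circ\hat a_n-\bar\varphi)\,d\nu\Big|\leq C\rho^{n-k}\|\varphi\|_\gamma\|\psi\|_\gamma.\]
Moreover, there is $\gamma_0>0$ such that $\|\bar\varphi\|_{\gamma_0}\leq C\|\varphi\|_{\mathrm{Lip}}$ on compact sets.
\end{proposition}
\begin{proof}
By \eqref{Ta}, every smooth function $\Psi$ with compact support satisfies
\begin{equation}\label{stokes}
\int\Psi\,d\nu=d^{-n}\int\Psi\,a_n^*\omega\wedge S+d^{-n}\int(g\circ\hat a_n)\,dd^c\Psi\wedge S.
\end{equation}
In particular, $\hat a_n^*\Omega\wedge S$ has mass $O(d^n)$ on compact sets.

Suppose first that $\varphi$ and $\psi$ are smooth, with $C^2$-norm at most one. Put $\Psi=\chi\cdot\psi\circ\hat a_k$. We have
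\[\pm dd^c\Psi\leq C\hat a_k^*\Omega,\qquad\pm dd^c(\Psi\cdot\varphi\circ\hat a_n)\leq C(\hat a_k^*\Omega+\hat a_n^*\Omega).\]
The wedge products of these forms with $S$ thus have mass $O(d^k)$ and $O(d^n)$ respectively. Applying \eqref{stokes} at time $n+l$ to $\Psi\cdot\varphi\circ\hat a_n$, we get
\begin{equation}\label{step}
\int\Psi\cdot\varphi\circ\hat a_n\,d\nu=d^{-n}\int\Psi\,\hat a_n^*(\varphi\theta_l)\wedge S+O(d^{-l}).
\end{equation}

Let $p_l(\lambda)$ be the integral of $\varphi\theta_l$ on $\{\lambda\}\times\P^1$. Then $\|p_l\|_{C^2}\leq CA^l$, and $|p_l-\bar\varphi|\leq Cd^{-l}$ by \eqref{green}. In each fiber, we solve $dd^c_zU=\varphi\theta_l-p_l\omega$ by convolution with the Green kernel of the sphere. This kernel is integrable and invariant under rotations, so $\|U\|_{C^2}\leq CA^l$ on $\Lambda\times\P^1$. Therefore
\[\varphi\theta_l=p_l\,\omega+dd^cU+R,\]
where $R$ is a real $(1,1)$-form of norm at most $CA^l$ whose restriction to each fiber vanishes. By the Cauchy--Schwarz inequality,
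\[\pm R\leq CA^l(d^{-n/2}\omega+d^{n/2}\omega_\Lambda).\]

We insert this decomposition in \eqref{step}. The term $R$ contributes $O(A^ld^{-n/2})$. The term $dd^cU$ contributes $O(A^ld^{k-n})$, after an integration by parts. By \eqref{stokes} applied to $\Psi p_l$, the term $p_l\omega$ contributes $\int\Psi p_l\,d\nu+O(A^ld^{k-n})$. The quantity to be estimated is thus $O(d^{-l}+A^ld^{-(n-k)/2})$. Taking for $l$ the integer part of a small multiple of $n-k$, we obtain a bound $C\rho_0^{n-k}$ with $\rho_0<1$.

For H\"older functions of norm one, regularization at scale $s$ gives the bound $C(s^\gamma+s^{-4}\rho_0^{n-k})$. We take $s=\rho_0^{(n-k)/8}$.

Finally, let $\|\varphi\|_{\mathrm{Lip}}\leq1$, and form $p_l$ from the regularization of $\varphi$ at scale $d^{-l/2}$. Then $|p_l-\bar\varphi|\leq Cd^{-l/2}$, and $p_l$ is $CA^l$-Lipschitz. As this holds for every $l$, the last claim follows.
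\end{proof}

\subsection{Parametric Lyapunov exponents}
The next lemma is proved by the classical Rademacher--Menshov argument.

\begin{lemma}\label{slln}
Let $p,\kappa\geq0$, and let $(\varphi_j)$ satisfy $\|\varphi_j\|_{\mathrm{Lip}}\leq C(j+2)^p$ and $\|\varphi_j\|_\infty\leq C(j+2)^\kappa$. Then, $\nu$-almost everywhere,
\[\sum_{j<n}(\varphi_j\circ\hat a_j-\bar\varphi_j)=O(n^{1/2+\kappa}\log^3n).\]
\end{lemma}
\begin{proof}
Let $X_j=\varphi_j\circ\hat a_j-\bar\varphi_j$. We use Proposition~\ref{decay} with $\psi=\varphi_k-\bar\varphi_k$. For $k\leq j<2^s$, it gives
\[\Big|\int X_kX_j\,\chi\,d\nu\Big|\leq C\min(4^{\kappa s},4^{ps}\rho^{j-k}).\]
So every interval $J\subset[0,2^s)$ satisfies $\int(\sum_{j\in J}X_j)^2\chi\,d\nu\leq Cs4^{\kappa s}\#J$.

Let $Y_s$ be the sum of $(\sum_{j\in J}X_j)^2$ over all dyadic subintervals $J$ of $[0,2^s)$. Then $\int Y_s\,\chi\,d\nu\leq Cs^22^s4^{\kappa s}$. By Borel--Cantelli, almost everywhere on $\{\chi>0\}$ we have $Y_s\leq s^42^s4^{\kappa s}$ for large $s$. For $2^{s-1}\leq n<2^s$, the interval $[0,n)$ is a union of at most $s$ dyadic intervals. Hence $(\sum_{j<n}X_j)^2\leq sY_s$.
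\end{proof}

\begin{theorem}\label{typical}
There is $\alpha>0$ with the following property. For $\nu$-almost every $\lambda$, the orbit $z_n=a_n(\lambda)$ equidistributes towards $\mu_\lambda$ and meets $\Crit(f_\lambda)$ finitely many times. If it avoids $\Crit(f_\lambda)$, then it satisfies \eqref{exp} for some $C$, and
\begin{gather}
\log|(f_\lambda^n)'(z_0)|=nL(\lambda)+O(n^{1/2+\kappa})\quad\text{for every }\kappa>0,\label{lyap}\\
\sum_{j<n}|f_\lambda'(z_j)|^{-\alpha}=O(n).\label{visits}
\end{gather}
\end{theorem}
\begin{proof}
Equidistribution follows from Lemma~\ref{slln}, applied to a countable dense set of Lipschitz functions on $\P^1$.

Let $1\leq j\leq\sqrt k$. Choose $0\leq\varphi\leq1$, equal to $1$ where $|(f_\lambda^j)'|\leq k^{-\beta}d^{j/2}$ and to $0$ where $|(f_\lambda^j)'|\geq2k^{-\beta}d^{j/2}$, with Lipschitz norm at most $Ck^\beta A^{\sqrt k}$. Lemma~\ref{small} gives $\bar\varphi\leq Ck^{-3}$. By Proposition~\ref{decay} with $\psi=1$,
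\[\int\chi\cdot\varphi\circ\hat a_k\,d\nu\leq Ck^{-3}+Ck^\beta A^{\sqrt k}\rho^k.\]
This is summable over the pairs $(j,k)$. So for almost every $\lambda$ there is $k_0$ such that
\[|(f_\lambda^j)'(z_k)|\geq k^{-\beta}d^{j/2}\qquad(k\geq k_0,\ j\leq\sqrt k).\]
In particular, $z_k$ is not critical for $k\geq k_0$.

Now let $k\geq k_0$ and let $j$ be arbitrary. Cut the time interval $[k,k+j)$ into consecutive blocks, where a block starting at time $k'$ has length $\lfloor\sqrt{k'}\rfloor$, except that the last one may be shorter. If $k_0$ is large, the derivative along a full block of length $l$ is at least $d^{l/3}$. Hence
\[|(f_\lambda^j)'(z_k)|\geq(k+j)^{-\beta}d^{j/3}\geq C^{-1}k^{-\beta}d^{j/4}.\]
If the orbit avoids the critical set, the times $k<k_0$ only change $C$. This proves \eqref{exp}.

Put $r_j=(j+2)^{-\beta-1}$, so that $|f_\lambda'(z_j)|\geq r_j$ for large $j$. For $\varphi_j=\log\max(|f_\lambda'|,r_j)$, Lemma~\ref{small} gives $0\leq\bar\varphi_j-L\leq Cr_j^{\alpha_0}$, which is summable. So \eqref{lyap} follows from Lemma~\ref{slln}.

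Finally, let $\alpha=\min(\frac{\alpha_0}2,\frac1{4\beta+4})$ and $\varphi_j=\max(|f_\lambda'|,r_j)^{-\alpha}$. The functions $\bar\varphi_j$ are uniformly bounded, by Lemma~\ref{small}. Lemma~\ref{slln} with $\kappa=\frac14$ gives \eqref{visits}.
\end{proof}

Applying the theorem to all the marked points $a_N$ proves the first assertion of Theorem~\ref{E}(1).

\subsection{Transversality}
Let $\fa=(a_1,\dots,a_m)$ be an $m$-tuple of marked points. Put
\[\mu_\fa=T_{a_1}\wedge\dots\wedge T_{a_m},\qquad\xi_n=(a_{1,n},\dots,a_{m,n}).\]

\begin{proposition}\label{transverse}
For $\mu_\fa$-almost every $\lambda$, there are infinitely many $n$ such that $|D\xi_n(\lambda)v|\geq d^{n/8}|v|$ for all $v\in\C^m$.
\end{proposition}
\begin{proof}
Write $a_{i,n}=[P_i:Q_i]$, with $P_i,Q_i$ holomorphic and without common zero, and let $N_i=|P_i|^2+|Q_i|^2$. The function $\frac12\log N_i$ is a potential of $a_{i,n}^*\omega$. After multiplying $(P_i,Q_i)$ by a nonvanishing holomorphic function, we may therefore assume $|\log N_i|\leq Cd^n$.

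In orthonormal frames, $D\xi_n$ is the matrix with rows $(P_i\,dQ_i-Q_i\,dP_i)/N_i$. Let $J$ be the squared modulus of its determinant. Let $H$ be $1$ plus the sum of the squared moduli of its minors of order $m-1$. With $dV$ the Lebesgue measure, \eqref{CLN} gives
\[\mu_n:=d^{-mn}\bigwedge_ia_{i,n}^*\omega\leq Cd^{-mn}J\,dV,\qquad\int\chi H\,dV\leq Cd^{(m-1)n}.\]

For $1\leq t\leq d^n$, the positive function $(J+tH)\prod_iN_i^2$ is a sum of squared moduli of holomorphic functions. Its logarithm $u_t$ is thus smooth and plurisubharmonic. Since $1\leq J+tH\leq CA^n$, we have $|u_t|\leq Cd^n$. Consider
\[\psi=u_{d^{n/2}}-u_{d^{n/4}}=\log\frac{J+d^{n/2}H}{J+d^{n/4}H}\geq0.\]
As $J\psi\leq d^{n/2}H$, we have $\int\chi\psi\,d\mu_n\leq Cd^{-n/2}$.

We now compare $\mu_n$ with $\mu_\fa$. By \eqref{Ta},
\[\mu_\fa-\mu_n=d^{-n}\sum_idd^c(g\circ\hat a_{i,n})\wedge S_i,\qquad S_i=\bigwedge_{j<i}T_{a_j}\wedge\bigwedge_{j>i}d^{-n}a_{j,n}^*\omega.\]
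The positive closed currents $S_i$ have locally bounded mass, uniformly in $n$. The plurisubharmonic functions $u=d^{-n}u_t$ are uniformly bounded. The CLN inequality for $u$ and $(u+C)^2$ bounds the masses of $dd^cu\wedge S_i$ and $du\wedge d^cu\wedge S_i$ on $\supp\chi$. It therefore bounds the mass of $dd^c(\chi u)\wedge S_i$. So $dd^c(\chi\psi)\wedge S_i$ has mass $O(d^n)$, and an integration by parts yields
\[\int\chi\psi\,d\mu_\fa\leq C.\]

On $Z_n=\{J\leq d^{n/4}H\}$ we have $\psi\geq\frac n4\log d-\log2$. Hence $\int_{Z_n}\chi\,d\mu_\fa=O(1/n)$, and almost every $\lambda$ lies outside $Z_n$ for infinitely many $n$. Outside $Z_n$, Cramer's rule gives $\|(D\xi_n)^{-1}\|^2\leq H/J\leq d^{-n/4}$.
\end{proof}

\section{Bifurcation entropy}\label{entropy}

\subsection{The shape of small Bowen balls}\label{shape}
Fix $I$ with $\mu_I\neq0$, say $I=\{1,\dots,m\}$. For $i\in I$ and any $j$, the identity $c_{i,n}\equiv c_j$ holds for at most one $n$, since otherwise \eqref{Ta} would give $T_{c_i}=0$. So there is $N\geq1$ such that the orbits of the marked points $a_i=c_{i,N}$, $i\in I$, avoid the critical set outside a countable union of proper analytic sets. Let $\fa=(a_1,\dots,a_m)$. Then
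\[\mu_\fa=d^{mN}\mu_I,\qquad B_{n+N}(\lambda,\eps)\subset B_{\fa,n}(\lambda,\eps).\]

We call $\lambda$ \emph{typical} if the orbits of the $a_i(\lambda)$ avoid the critical set and satisfy all the conclusions of Theorem~\ref{typical}, and if the conclusion of Proposition~\ref{transverse} holds. Taking $S=\bigwedge_{j\neq i}T_{a_j}$, we see that $\mu_I$-almost every parameter is typical. Put $b=12(\beta+1)$, so that $n^{-b}=q^{-12}$.

\begin{proposition}\label{polydisc}
Let $\lambda_0$ be typical, and let $|M_n^i|=|(f_{\lambda_0}^n)'(a_i(\lambda_0))|$. For large $n$, there is an open set $\cP_n$ containing $B_{\fa,n}(\lambda_0,n^{-b})$ such that $\mu_\fa(\cP_n)\leq Cd^{-mn}$ and
\[B\Big(\lambda_0,\frac{n^{-b}}{\max_i|M^i_n|}\Big)\subset\cP_n\subset B\Big(\lambda_0,\frac1{\min_i|M_n^i|}\Big).\]
\end{proposition}
\begin{proof}
Write $\lambda=\lambda_0+t$. Apply Lemma~\ref{shadow} to the orbit of each $a_i(\lambda_0)$, and use the corresponding coordinates. The functions
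\[\phi_i(t)=a_i(\lambda_0+t)-\sigma_i(t,0)\]
are holomorphic and bounded by $1$ for $|t|<q^{-5}$, and they vanish at $0$. Differentiating $f^n_{\lambda_0+t}(\sigma_i(t,0))=0$, we find that $D\phi_i(0)$ equals
\[\tau_{i,n}:=Da_{i,n}(\lambda_0)/M_n^i.\]

The chain rule gives $|\tau_{i,n+1}-\tau_{i,n}|\leq C/|M^i_{n+1}|$, as in \cite{AGMV}. By \eqref{sum}, $\tau_{i,n}$ converges to a linear form $\tau_i$, and $|M_n^i|\,|\tau_i-\tau_{i,n}|\leq Cq$. If a vector $v\neq0$ were annihilated by all the $\tau_i$, we would have $|D\xi_n(\lambda_0)v|\leq Cq|v|$ for all large $n$. This contradicts Proposition~\ref{transverse}. So $\tau=(\tau_1,\dots,\tau_m)$ is invertible.

By the Cauchy estimates, $\phi=(\phi_1,\dots,\phi_m)$ satisfies $D\phi=\tau+o(1)$ uniformly on $V=\{|t|<q^{-11}\}$. Thus $\phi$ is bi-Lipschitz on $V$, with constants independent of $n$, and $\phi(V)$ contains the ball of radius $C^{-1}q^{-11}$. For $\eta\leq1$, let
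\[\cP(\eta)=\{\lambda_0+t:\ t\in V,\ |\phi_i(t)|<\eta/|M_n^i|\text{ for all }i\}.\]
As the $|M_n^i|$ grow exponentially, $\phi$ identifies $\cP(\eta)$ with a full polydisc. We set $\cP_n=\cP(q^{-6})$. The two Euclidean inclusions follow from the bi-Lipschitz property.

Let $\lambda\in B_{\fa,n}(\lambda_0,q^{-12})$. Uniqueness in Lemma~\ref{shadow} gives $a_i(\lambda)=\sigma_i(t,w_i)$ with $|w_i|\leq2q^{-12}$. So $|\phi_i(t)|\leq3q^{-12}/|M^i_n|$, and $\lambda\in\cP_n$.

Let $\lambda\in\cP(2q^{-6})$. The map
\[w\mapsto w-M_n^i\big(\sigma_i(t,w)-a_i(\lambda)\big)\]
is $\frac12$-Lipschitz on $\{|w|\leq q^{-5}\}$ and sends $0$ to $M_n^i\phi_i(t)$. It therefore has a fixed point, which means that $|a_{i,n}(\lambda)|\leq q^{-5}$. By \eqref{Ta}, the current $T_{a_i}$ has on $\cP(2q^{-6})$ the potential
\[d^{-n}\big(\tfrac12\log(1+|a_{i,n}|^2)+g\circ\hat a_{i,n}\big)=O(d^{-n}).\]
For two concentric polydiscs of ratio $2$, the constant in the CLN inequality does not depend on the radii. Hence $\mu_\fa(\cP_n)\leq Cd^{-mn}$.
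\end{proof}

\subsection{Speed in the Brin--Katok formula}\label{speed}
The lower bound in Theorem~\ref{A} is \eqref{lower}. We prove the upper bound $\mu_I$-almost everywhere, which suffices since $I$ is arbitrary.

Let $G\subset K$ be a Borel set of typical parameters on which \eqref{exp} holds with a uniform constant, and on which
\begin{equation}\label{unif}
\mu_\fa(B_{\fa,n}(\lambda,n^{-b}))\leq Cd^{-mn}\qquad(n\geq n_0)
\end{equation}
with uniform $C$ and $n_0$. Countably many such sets cover $\mu_I$-almost all of $\Lambda$.

\subsubsection{Coding by preimages}
Fix a large $n$. Divide $K\times(\P^1)^m$ into at most $n^C$ cells of diameter at most $q^{-15}$. We say that $\lambda'\in G$ belongs to the cell which contains $(\lambda',\xi_n(\lambda'))$.

For each cell to which some parameter belongs, choose one such parameter $\lambda_*\in G$, and put $f_*=f_{\lambda_*}$. Choose also $w\in(\P^1)^m$ within $q^{-15}$ of $\xi_n(\lambda_*)$, with no coordinate in the countable postcritical set of $f_*$. If $\lambda'\in G$ belongs to this cell, Lemma~\ref{shadow} based at $\lambda'$ provides a point
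\[y(\lambda')=(y_1,\dots,y_m)\in f_*^{-n}(w_1)\times\dots\times f_*^{-n}(w_m)\]
such that
\begin{equation}\label{code}
\dist\big(f_*^j(y_i),a_{i,j}(\lambda')\big)\leq4q^{-13}\leq n^{-b}/3\qquad(0\leq j\leq n).
\end{equation}
Two parameters with the same cell and the same $y$ are at $d_{\fa,n}$-distance less than $n^{-b}$.

\subsubsection{Proof of Theorem~\ref{A}}
Let $R_n(\lambda,r)$ be the number of pairs $(i,j)$, with $i\leq m$ and $j<n$, such that $\dist(a_{i,j}(\lambda),\Crit(f_\lambda))\leq r$.

Let $\lambda\in G$ and $n^{-b}\leq\eps\leq\eps_0$, with $\eps_0$ small. Consider the parameters $\lambda'\in G\cap B_{\fa,n}(\lambda,\eps)$ which belong to a given cell. If there are any, then $|\lambda_*-\lambda|\leq2\eps$. By \eqref{code}, the point $f_*^j(y_i)$ lies in $\D(a_{i,j}(\lambda),2\eps)$.

We claim that $f_*$ is injective on $\D(z,2\eps)$ if $\dist(z,\Crit(f_\lambda))>C_1\eps$, where $C_1$ is a large constant. Indeed, the critical points depend on the parameter in a Lipschitz way. In centered coordinates at $z$ and $f_*(z)$, the poles of $f_*$ stay away from $0$, so that $|f_*''/f_*'|\leq C/\dist(\cdot,\Crit(f_*))$ near $0$. Hence $f_*'/f_*'(0)$ has positive real part on the disc, which proves the claim.

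Going backwards from $w$, we have at most $d$ choices at each pair $(i,j)$ counted by $R_n(\lambda,C_1\eps)$, and at most one choice at the other pairs. So $y(\lambda')$ takes at most $d^{R_n(\lambda,C_1\eps)}$ values. Summing over the cells and using \eqref{unif}, we get
\[\mu_\fa\big(G\cap B_{\fa,n}(\lambda,\eps)\big)\leq n^Cd^{-mn+R_n(\lambda,C_1\eps)}.\]

Now apply \eqref{compare} with $\nu=\mu_\fa|_G$ and $\nu'=\mu_\bif$. For almost every $\lambda\in G$ and all large $n$, we obtain
\begin{equation}\label{upper}
\mu_\bif(B_n(\lambda,\eps))\leq n^Cd^{-mn+R_n(\lambda,4C_1\eps)}\qquad(n^{-b}\leq\eps\leq\eps_0/4).
\end{equation}
Since $|f_\lambda'|\leq C\dist(\cdot,\Crit(f_\lambda))$, estimate \eqref{visits} gives $R_n(\lambda,r)\leq Cnr^\alpha$. This proves the upper bound for $\eps\geq n^{-b}$.

By \eqref{exp}, $R_n(\lambda,4C_1n^{-b})=0$ for large $n$. So the bound for smaller $\eps$ follows by monotonicity. The finitely many remaining values of $n$ are absorbed in $C$. \qed

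\subsection{The exact speed in maximal families}
Assume that the family is maximal. Then $T_{c_j}=0$ for $j>m$, so $\mu_\bif=m!\,\mu_I$. An identity $c_{i,n}\equiv c_j$, with $i\leq m$ and $(i,n)\neq(j,0)$, would give $d^nT_{c_i}=T_{c_j}$ and hence $\mu_I=0$. So we may take $N=1$, which completes the proof of Theorem~\ref{E}(1). We may also assume that $c_1,\dots,c_m$ are simple critical points at typical parameters.

Let $\lambda$ be typical. By \eqref{exp}, the points $c_1(\lambda),\dots,c_m(\lambda)$ lie in the Julia set $\mathcal J_\lambda$ and satisfy the Collet--Eckmann condition. The other critical points are fixed, so there is no parabolic cycle. Such a map has the exponential shrinking property \cite{PRS}: there are $r_0>0$ and $\rho<1$ such that, for all $x\in\mathcal J_\lambda$ and $j\geq0$,
\begin{equation}\label{shrink}
\text{every component of }f_\lambda^{-j}(\D(x,r_0))\text{ has diameter at most }\rho^j/10.
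\end{equation}

\begin{lemma}\label{mass}
For typical $\lambda$ and $i\leq m$, we have $\mu_\lambda(\D(c_i(\lambda),r))=r^{2\log d/L(\lambda)+o(1)}$ as $r\to0$.
\end{lemma}
\begin{proof}
First, $\mu_\lambda(\D(x,r))\geq r^C$ for $x\in\mathcal J_\lambda$ and small $r$; compare \cite{RL}. Indeed, let $j$ be the least integer with $\rho^j\leq r$. By \eqref{shrink}, $\D(x,r)$ contains a component of $f_\lambda^{-j}(\D(f^j_\lambda(x),r_0))$, and this component has measure at least $C^{-1}d^{-j}$.

Apply Lemma~\ref{shadow} with $t=0$ to the orbit of the critical value $a_i(\lambda)$. The map $f_\lambda^n$ sends $V_n=\sigma(0,\{|w|<q^{-5}\})$ bijectively onto a disc of radius comparable to $q^{-5}$, centered on $\mathcal J_\lambda$. So $\mu_\lambda(V_n)=d^{-n}n^{O(1)}$.

By the bound on $\partial_w\sigma$ and by \eqref{lyap}, $V_n$ lies between two discs centered at $a_i(\lambda)$, of radii $e^{-nL(\lambda)+o(n)}$. Hence $\mu_\lambda(\D(a_i(\lambda),r))=r^{\log d/L(\lambda)+o(1)}$. The lemma follows, because $f_\lambda$ has local degree two at $c_i(\lambda)$.
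\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Equidistribution gives
\[\limsup_n\tfrac1nR_n(\lambda,r)\leq m\,\mu_\lambda\{\dist(\cdot,\Crit(f_\lambda))\leq r\}.\]
The fixed critical points lie outside $\mathcal J_\lambda$. So \eqref{upper} and Lemma~\ref{mass} give
\[m\log d-\underline h_{\mu_\bif}(\lambda,\eps)\leq\eps^{2\log d/L(\lambda)+o(1)}.\]
It remains to bound $m\log d-\overline h_{\mu_\bif}(\lambda,\eps)$ from below.

Fix a rational $\gamma>0$. We take $G$ as in Section~\ref{speed}, and we require in addition that the following hold on $G$, with uniform $r_0$ and $\rho$:
\begin{itemize}
\item property \eqref{shrink};
\item $\mu_\lambda(\D(c_1(\lambda),r))\geq r^\gamma$ for $r\leq r_0$;
\item the disc $\D(c_1(\lambda),r_0)$ contains no other critical point;
\item the local involution $\iota$ with $f_\lambda\circ\iota=f_\lambda$ is defined on this disc, fixes only $c_1(\lambda)$, and at most doubles the distance to $c_1(\lambda)$.
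\end{itemize}
By Lemma~\ref{mass}, countably many such sets cover almost all parameters with $2\log d/L(\lambda)<\gamma$. Fix a small dyadic $\eps$. Let $r=\eps|\log\eps|^{-\beta-1}$, and let $\ell$ be the least integer with $\rho^\ell\leq r$. Thus $\ell=O(|\log\eps|)$.

\smallskip
\emph{Step 1: pull-backs of a critical disc.} Let $\lambda_*\in G$ and $c=c_1(\lambda_*)$. The set $V=\D(c,r)\cup\iota(\D(c,r))$ is connected and contained in $\D(c,2r)$. For $j\geq\ell$, the components of $f_*^{-j}(V)$ have diameter at most $r/10$, by \eqref{shrink}.

For $j\leq\ell$, \eqref{exp} shows that $\D(c,C^{-1}\ell^{-\beta})$ contains no critical value of $f_*^j$. The inverse branches of $f_*^j$ on this disc have images of diameter at most $1/10$. By the Schwarz lemma, the components of $f_*^{-j}(V)$ have diameter at most $Cr\ell^\beta$. As $\eps$ is small, all components of all the sets $f_*^{-j}(V)$, $j\geq0$, have diameter at most $\eps/10$.

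\smallskip
\emph{Step 2: exchanging branches.} Let $G'$ be the set of $\lambda'\in G$ such that, for all $n\geq n_1$, the point $a_{1,j}(\lambda')$ lies in $\D(c_1(\lambda'),r/4)$ for at least $\frac12(r/4)^\gamma n$ times $j<n$. By equidistribution, these sets exhaust $G$ as $n_1\to\infty$.

Let $\lambda'\in G'$, let $n$ be large, and use the coding of Section~\ref{speed}. By \eqref{code}, the orbit $x_j=f_*^j(y_1)$ visits $\D(c,r/2)$ at times $j_1<\dots<j_p<n$ with gaps at least $\ell$, where
\[p\geq\theta n,\qquad\theta=\frac{(r/4)^\gamma}{2\ell}=\eps^{\gamma+o(1)}.\]

We construct backward orbits $x_n'=w_1,x'_{n-1},\dots,x_0'$ of $f_*$. They follow $(x_j)$ until time $j_p$. On reaching a time $j_s$ at a point $x\in\D(c,r)$, we choose $x'_{j_s}\in\{x,\iota(x)\}\subset V$. These two points are distinct, since $w_1$ is not postcritical. We then continue backwards, by some fixed rule, inside the components of the sets $f_*^{-(j_s-j)}(V)$ which contain $x_j$. By Step 1, we reach time $j_{s-1}$ within $r/10$ of $x_{j_{s-1}}$, hence in $\D(c,r)$, and the construction goes on.

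We obtain $2^p$ distinct points of $f_*^{-n}(w_1)$ whose orbits stay within $\eps/10$ of $(x_j)$. Substituting them for $y_1$ gives $2^p$ points of $\prod_if_*^{-n}(w_i)$ attached to $\lambda'$.

\smallskip
\emph{Step 3: counting.} Let $\lambda',\lambda''\in G'$ belong to the same cell, with $d_{n+1}(\lambda',\lambda'')\geq\eps$. The two parameters are $q^{-15}$-close, and the $c_i$ with $i>m$ are fixed. So for large $n$ the separation occurs at some $a_{i,j}$, with $i\leq m$ and $j\leq n$. By \eqref{code} and Step 2, the sets of points attached to $\lambda'$ and to $\lambda''$ are disjoint. As $\prod_if_*^{-n}(w_i)$ has $d^{mn}$ elements,
\[\cN_{n+1}(G',\eps)\leq n^Cd^{mn}2^{-\theta n}.\]

By Lemma~\ref{cover} and Borel--Cantelli, almost every $\lambda\in G'$ satisfies
\[\mu_\bif(B_{n+1}(\lambda,\eps))\geq n^{-C-2}d^{-mn}2^{\theta n}\]
for large $n$. Thus $m\log d-\overline h_{\mu_\bif}(\lambda,\eps)\geq\theta\log2=\eps^{\gamma+o(1)}$ almost everywhere on $G$. This holds for all small dyadic $\eps$, hence for all small $\eps$ by monotonicity. Letting $\gamma$ decrease to $2\log d/L(\lambda)$ ends the proof.
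\end{proof}

\subsection{Measures of maximal entropy}
Let $K'\subset\Lambda$ be a compact neighborhood of $K$. Consider the map
\[F(\lambda,z_1,\dots,z_m)=(\lambda,f_\lambda(z_1),\dots,f_\lambda(z_m))\]
on $K'\times(\P^1)^m$. It is the restriction of a $C^\infty$ map of a compact manifold: embed a neighborhood of $K'$ in a real torus, and extend $\lambda\mapsto f_\lambda$ smoothly. Let $\Gamma_I$ be the graph of $(c_i)_{i\in I}$. We use four known results.
\begin{enumerate}
\item[(a)] Let $E_n$ be $(n,\eps)$-separated sets for $F$. Some limit $\hat\nu$ of the uniform measures on their orbit segments of length $n$ is invariant and has entropy at least $\limsup\frac1n\log\#E_n$. This is Misiurewicz's argument, see \cite[proof of Theorem 8.6]{Wa}.
\item[(b)] Entropy is upper semicontinuous on the $F$-invariant probability measures \cite{Ne}.
\item[(c)] The map $f_\lambda\times\dots\times f_\lambda$ has topological entropy $m\log d$, and $\mu_\lambda^{\otimes m}$ is its only measure of maximal entropy \cite{Gu}.
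\item[(d)] For $\gamma>0$, there are $\eps',C>0$ such that $F^k(\Gamma_I\cap B)$ has volume at most $Ce^{\gamma k}$, for every $k$ and every Bowen ball $B$ of $F$ of radius $\eps'$ and length greater than $k$ \cite{Yo}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{U}]
(1) Let $Y_n$ be the set of $(\lambda,z)\in K'\times(\P^1)^m$ such that the empirical measure of length $n$ of $z$ is at distance at least $\delta/2$ from $\mu_\lambda^{\otimes m}$. We claim that there is $\vartheta_0>0$ such that, for every $\eps'$ and all large $n$, the set $Y_n$ is covered by $e^{-\vartheta_0n}d^{mn}$ Bowen balls of length $n$ and radius $\eps'$.

By the Arzel\`a--Ascoli theorem, there are finitely many functions
\[\tilde\varphi(\lambda,z)=\varphi(z)-\int\varphi\,d\mu_\lambda^{\otimes m},\]
with $\varphi$ Lipschitz, such that at each point of $Y_n$ one of them has Birkhoff average at least $\delta/4$. By (a), it suffices to show that, for each of them, the supremum of the entropies of invariant measures with $\int\tilde\varphi\,d\hat\nu\geq\delta/4$ is less than $m\log d$. If such measures exist, the supremum is attained, by (b). Every ergodic measure is carried by a fiber. So by (c), a measure of entropy $m\log d$ is an average of measures $\delta_\lambda\otimes\mu_\lambda^{\otimes m}$, and it gives $\tilde\varphi$ integral zero. The claim follows.

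Let $E$ be a $(d_n,\eps)$-separated subset of $K\cap\{\Delta_n\geq\delta\}$. We may assume that $\eps$ is small. Then $U=\bigcup_{\lambda\in E}B_n(\lambda,\eps/2)$ is contained in $K'\cap\{\Delta_n\geq\delta/2\}$. So for every $I$, the part of $\Gamma_I$ above $U$ lies in $Y_n$. Lemma~\ref{volume}, for the tuple of all critical points, gives
\[\#E\leq C\eps^{-2m}\int_U\Theta_n^m.\]

Expand $\Theta_n^m$ into $O(n^m)$ products, and let $k=\lfloor(1-\eta)n\rfloor$ with $\eta>0$ small. A product containing $\omega_\Lambda$, or some $c_{i,j}^*\omega$ with $j\leq k$, has mass $O(d^{(m-\eta)n})$ by \eqref{CLN}. For any other product, choose $I$ with $m$ elements containing all the indices $i$ that occur. This product is bounded by
\[CA^{\eta n}\Big(\omega_\Lambda+\sum_{i\in I}c_{i,k}^*\omega\Big)^m.\]
By the claim and (d), its integral over $U$ is at most $CA^{\eta n}e^{(\gamma-\vartheta_0)n}d^{mn}$. We choose $\gamma$ and $\eta$, independently of $\eps$, such that $A^\eta e^\gamma\leq e^{\vartheta_0/2}$. This proves (1).

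\smallskip
(2) Suppose that $\liminf\Delta_n>0$ on a set of positive measure. Then there are $\delta>0$ and a compact set $X$ of positive measure on which $\Delta_n\geq\delta$ for all large $n$. By (1), $h(X)<m\log d$. This proves the first assertion.

Suppose now that $\nu$ has maximal local entropy. Fix $K$ and $\delta$, and let $\vartheta$ be given by (1). Almost all of $K$ is covered by countably many sets $X$ on which $\nu(B_n(\lambda,\eps))\leq e^{\vartheta n/2}d^{-mn}$ for all $n\geq n_0$, with $\eps$ and $n_0$ fixed. Lemma~\ref{cover} gives $\nu(X\cap\{\Delta_n\geq\delta\})\leq e^{-\vartheta n/2}$ for large $n$. We conclude by Borel--Cantelli.

\smallskip
(3) Let $X_0\subset\supp\mu_\bif$ be a compact set of positive measure, at each point of which Theorem~\ref{A} holds. The measure $\mu_\bif$ has no atoms. So we can construct finite families $\mathcal X_s$ of disjoint compact sets of positive measure, with $\mathcal X_0=\{X_0\}$, such that for $s\geq1$:
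\begin{itemize}
\item each member of $\mathcal X_s$ has diameter at most $e^{-s^2}$ and lies in a member of $\mathcal X_{s-1}$;
\item the members of $\mathcal X_s$ contained in $X\in\mathcal X_{s-1}$ carry together between a third and a half of $\mu_\bif(X)$.
\end{itemize}
Give $X_0$ the mass $\mu_\bif(X_0)$. At each generation, share the mass of a set among its members in proportion to $\mu_\bif$. The limit measure $\nu_0$ is carried by a $\mu_\bif$-null set, and $\nu_0(X)\leq3^s\mu_\bif(X)$ for $X\in\mathcal X_s$.

We have $d_n\leq CA^n\dist$. So for $s=\lceil C\sqrt n\rceil$ and large $n$, every member of $\mathcal X_s$ that meets $B_n(\lambda,\eps)$ lies in $B_n(\lambda,2\eps)$. Hence
\[\nu_0(B_n(\lambda,\eps))\leq e^{O(\sqrt n)}\mu_\bif(B_n(\lambda,2\eps)).\]
By Theorem~\ref{A} and \eqref{lower}, $\nu_0$ has maximal local entropy.

Perform this construction in each open set of a countable basis which meets $\supp\mu_\bif$. Let $\nu$ be a convergent sum of the resulting measures, with positive weights. It is singular with respect to $\mu_\bif$ and has the same support. It has maximal local entropy by \eqref{compare} and \eqref{lower}.
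\end{proof}

By Lemma~\ref{cover}, every set of positive measure for this $\nu$ has entropy $m\log d$. Compact sets disjoint from its support have smaller entropy, by \cite{DGV1}. So $\nu$ has both of the properties to which the question of \cite{DGV1} refers.

\subsection{Application to pointwise dimension}
\begin{proof}[Proof of Theorem~\ref{E}(2)]
Fix $I$ and $\fa$ as in Section~\ref{shape}, and assume $\kappa<\frac12$. For $\mu_\fa$-almost every $\lambda$, Proposition~\ref{polydisc} and \eqref{lower} give $\mu_\fa(\cP_n)=d^{-mn}n^{O(1)}$. By \eqref{lyap}, both radii in Proposition~\ref{polydisc} are $\exp(-nL(\lambda)+O(n^{1/2+\kappa}))$. So for small $r$ there are integers
\[n_\pm=|\log r|/L(\lambda)+O(|\log r|^{1/2+\kappa})\]
with $\cP_{n_+}\subset B(\lambda,r)\subset\cP_{n_-}$. This proves the formula for $\mu_\fa$.

Finally, $\mu_\fa$ is absolutely continuous with respect to $\mu_\bif$. By the Lebesgue--Besicovitch differentiation theorem, the ratio $\mu_\fa(B(\lambda,r))/\mu_\bif(B(\lambda,r))$ has a finite positive limit $\mu_\fa$-almost everywhere. The formula therefore holds for $\mu_\bif$.
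\end{proof}

A typical parameter has an infinite critical orbit, so it is not a Latt\`es map, and $L(\lambda)>\frac12\log d$ by \cite{Zd}. The pointwise dimension of $\mu_\bif$ is thus less than $2m$ almost everywhere. Hence $\mu_\bif$ is singular with respect to Lebesgue measure.

In the space of polynomials of degree $d$, a typical parameter has all its finite critical points in the Julia set. The Julia set is then connected, and $L(\lambda)=\log d$. So the critical values have exponent $\log d$, and $\mu_\bif$ is exact dimensional, of dimension $d-1$. For $d=2$, this recovers the theorem of Graczyk and \'Swi\k{a}tek without using external rays.

\end{document}
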